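\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tG}{\widetilde G}
\newcommand{\tV}{\widetilde V}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
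\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\AJ}{AJ}

\title{An $S$-unit theorem for cusp forms on $\GL_n$ and its inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F75, Secondary 11F67, 11F70}

\begin{document}

\begin{abstract}
To a cohomological cusp form of regular weight on $\GL_n$ over an arbitrary number field, or to its transfer to an inner form, we attach a space of ``$S$-units'' which obeys the analogues of Dirichlet's rank formula and of the product formula. Its regulator accounts for all periods of the cusp form in the cohomology of $S$-arithmetic groups, up to one overall factor, and also for the Abel--Jacobi invariants of Hecke operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cohomological cuspidal automorphic representation $\pi$ of $\GL_n$ over a number field $F$ gives differential forms on locally symmetric spaces. These spaces are rarely algebraic varieties, yet the periods of the forms are expected to come from a motive $\mathcal M[\pi]$. In the bottom degree there is essentially one period, the Whittaker period $p(\pi,\varepsilon)$ of Raghuram and Shahidi \cite{RS}. Hara and Namikawa \cite{HN} express it through Yoshida's invariants of $\mathcal M[\pi]$, under the conjectures of Clozel and Deligne and further hypotheses.

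There are two other sources of periods. First, $\pi$ occurs in several degrees, with a period matrix in each. Second, a Hecke operator which kills $\pi$ carries a cycle in the $\pi$-part of homology to a boundary, and one can integrate over the bounding chain. Numbers of the second kind are periods of $S$-arithmetic groups. For $n=1$, all of these periods are determinants of logarithms of $S$-units. The purpose of this article is to prove that the same structure is present for every $n$.

Let us describe the setting; details are in Sections~\ref{sec:not} and \ref{sec:coh}. Let $G$ be $\GL_n$ or an inner form of it over $F$. Let $\pi$ be a cuspidal representation of $G(\A)$ whose transfer to $\GL_n$ is cuspidal and cohomological of weight $\mu$. Fix a permissible signature $\varepsilon$ and a sufficiently large number field $E\subset\C$. Let $S$ be a finite set of finite places which are \emph{separated} for $\pi$ (Definition~\ref{dfn:sep}). Unramified places with distinct Satake parameters are separated, and so are split places where $\pi$ is essentially square-integrable. For $w\in S$ or $w\mid\infty$, the representation $\pi_w$ is induced from essentially square-integrable representations, say $r_w$ of them. Put
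\[
 \fa_S=\Bigl\{(u_{w,i})\in\bigoplus_{w\in S\cup\Sigma_\infty}\C^{r_w}\ \Bigm|\ \sum_{w,i}u_{w,i}=0\Bigr\},
 \qquad l_0=\dim\fa_\emptyset .
\]
Let $\cH_S^\bullet$ be the $\pi$-part of the Betti cohomology, over $E$, of the $S$-arithmetic subgroups of $G(F)$, with coefficients given by $\mu$, $\varepsilon$ and the dual of $\pi_S$. The automorphic description of cohomology makes $\cH_S^\bullet\otimes_E\C$ a free module of rank one over $\ext\fa_S^*$, generated in the bottom degree $b$. This module structure is defined by transcendental means.

We call $\mu$ \emph{regular} if $\mu_{\tau,1}>\dots>\mu_{\tau,n}$ for every embedding $\tau$ of $F$.

\begin{thm}\label{thm:A} $(=$ Theorem~$\ref{thm:main})$
Suppose that $\mu$ is regular, or that $l_0\le1$. There is a unique $E$-structure $U_S$ of $\fa_S$ such that
\[
 \cH_S^{b+i}=\bigl(\ext^i_E\,U_S^\vee\bigr)\cdot\cH_S^b\qquad\text{for all }i\ge0 .
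\]
The map $\ord(u)=(-u_{v,i}/\log q_v)_{v\in S,\,i}$ gives an exact sequence
\[
 0\longrightarrow U_\emptyset\longrightarrow U_S\xrightarrow{\ \ord\ }\bigoplus_{v\in S}E^{r_v}\longrightarrow0 .
\]
\end{thm}

For $n=1$, the space $U_S$ is spanned by the vectors $(\log|a|_w)_w$ with $a$ an $S$-unit of $F$. For $G=\GL_n$, the theorem says that the period matrix in degree $b+i$ is $p(\pi,\varepsilon)$ times the $i$-th exterior power of a single regulator matrix (Corollary~\ref{cor:whit}).

Next let $v$ be an unramified place with distinct Satake parameters $\alpha_1,\dots,\alpha_n$. Let $T$ be a spherical Hecke operator at $v$, with coefficients in $E$, which kills $\pi$. It has an Abel--Jacobi map $\AJ_T$, from rational classes of degree $q$ to complex classes of degree $q-1$ taken modulo rational ones (Section~\ref{sec:AJ}).

\begin{thm}\label{thm:B} $(=$ Theorem~$\ref{thm:AJ})$
Under the same hypothesis, let $u\in U_{\{v\}}$ be an element such that $\ord(u)$ is the gradient $(\alpha_i\,\partial\widehat T/\partial\alpha_i)_i$ of the Satake transform of $T$. Then in every degree $\AJ_T$ is, up to sign, contraction with the archimedean part of $u$.
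\end{thm}

Both theorems are unconditional. They need neither self-duality of $\pi$ nor any restriction on $F$, and they use no Galois representations.

Here is the strategy. Rationality of an exterior algebra follows from rationality of the image of its coproduct. We find this image at the boundary of the locally symmetric space of $\GL_{2n}$. The pole of $L(s,\pi\times\pi^\vee)$ produces a residual Speh representation $J$, whose constant term involves two copies of $\pi$. Locally, $J$ survives when the two copies are deformed in the same way, and not otherwise. As a result the cohomology of $J$ restricts onto the exterior algebra of the diagonal in $\fa_S^*\oplus\fa_S^*$ (Proposition~\ref{prop:local}). Restriction to the boundary is a topological operation, so this subspace is rational (Proposition~\ref{prop:rat}).

\begin{rem}
The action of $\ext\fa_\emptyset^*$ is that of Prasanna and Venkatesh \cite{PV}. They conjecture that it preserves rational cohomology when $\fa_\emptyset$ is given the rational structure coming from $H^1_{\mathcal M}(\mathcal O_F,\mathrm{Ad}\,\mathcal M[\pi](1))$. One expects $U_S$ to be the $S$-integral version of this group, and the elements $u$ of Theorem~\ref{thm:B} to be analogues of Flach's classes \cite{Fl}. We do \emph{not} identify $U_S$ with motivic cohomology. Nor do we treat trivial coefficients when $n\ge2$ and $l_0\ge2$: in that case $J$ has singular infinitesimal character and no cohomology.
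\end{rem}

\begin{rem}
Free $p$-adic actions of exterior algebras were constructed, under hypotheses on Galois representations, by Venkatesh \cite{Ve} and recently by Molin \cite{Mo}. These results do not give rationality. Blasius, Franke and Grunewald \cite{BFG} computed $S$-arithmetic cohomology with finite-dimensional coefficients by automorphic methods. For $n=1$, our boundary computation goes back to Harder \cite{Ha}, and the use of a rational boundary map to obtain period relations is the method of Harder and Raghuram \cite{HR}. Residual classes in their lowest degree were studied by Rohlfs and Speh \cite{RoS}. The automorphic module of Section~\ref{sec:res} also appears in Deng's work on $\mathrm{SL}_n(\mathbf Z)$ \cite{De}.
\end{rem}

The article is organized as follows. Section~\ref{sec:not} fixes notation. Section~\ref{sec:coh} defines $\cH_S^\bullet$ and the action on it. Section~\ref{sec:speh} contains the local study of Speh representations, and Section~\ref{sec:bdry} the global one. The main theorems are proved in Section~\ref{sec:main}.

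\section{Notation}\label{sec:not}

\subsection{Generality}

Let $F$ be a number field, $\Sigma_\infty$ its set of archimedean places, and $\A=F_\infty\times\A_f$ its ring of ad\`eles. The residue field at a finite place $v$ has $q_v$ elements. For a group $H$ over $F$ and a finite set $S$ of finite places, we write $H(\A_f)=H_S\times H^S$. Representations are smooth at finite places and are $(\fg,K)$-modules at archimedean places. The symbol $\Ind$ denotes unnormalized parabolic induction, and $\times$ between representations denotes normalized induction. Tensor products of graded spaces follow the Koszul sign rule.

At finite places, $\Ext$ is taken in the category of all smooth representations. For a reductive group this category is locally noetherian, so a representation of finite length has a resolution by finitely generated projectives. Hence $\Ext$ out of such a representation commutes with direct limits and with extension of scalars.

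\subsection{Groups and coefficient systems}

Let $D$ be a central division algebra over $F$ of index $d$. Put
\[
 G=\GL_m(D),\qquad \tG=\GL_{2m}(D),\qquad n=md .
\]
Let $P=MN\subset\tG$ be the upper triangular parabolic subgroup with $M=G\times G$. We write $\nu=|\Nrd|$, both locally and globally. The letter $K_\infty$ denotes the full standard maximal compact subgroup of the archimedean group at hand; for $P$ it is that of $M$. We embed $\R_{>0}$ diagonally in the archimedean centre of $G$ and of $\tG$.

Let $\mu=(\mu_\tau)_{\tau\colon F\hookrightarrow\C}$ be a dominant weight, with $\mu_\tau\in\mathbf Z^n$, and let $V_\mu$ be the algebraic representation of highest weight $\mu$. For a character $\varepsilon$ of $\pi_0(F_\infty^\times)$ put
\[
 V(\mu,\varepsilon)=V_\mu^\vee\otimes(\varepsilon\circ\Nrd).
\]
We use the same notation for $\tG$. Let $\sgn$ be the product of the sign characters at all real places. The number field $E\subset\C$ is always assumed to contain every $\tau(F)$ and to split every $D\otimes_{F,\tau}E$. Then $V(\mu,\varepsilon)$ is defined over $E$ as a representation of $G(F)$.

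\section{Cohomology of $S$-arithmetic groups}\label{sec:coh}

Fix a cuspidal automorphic representation $\pi$ of $G(\A)$ whose Jacquet--Langlands transfer to $\GL_n$ \cite{Ba,BR} is cuspidal and cohomological of weight $\mu$. Fix a \emph{permissible} $\varepsilon$, that is, one for which $\pi_\infty\otimes V$ has non-zero $(\fg,K_\infty)$-cohomology, where $V=V(\mu,\varepsilon)$. At a real place splitting $D$, both signs are permissible if $n$ is even, and exactly one is if $n$ is odd. Hence $\varepsilon'=\varepsilon\sgn^{n-1}$ is also permissible, and we put $V'=V(\mu,\varepsilon')$. We enlarge $E$ so that $\pi_f$ has a model over $E$, and fix one. For these facts see \cite{Cl,GR}.

\subsection{Local components}

If $w$ is archimedean, or is finite and splits $D$, then
\[
 \pi_w=\delta_{w,1}\times\dots\times\delta_{w,r_w}
\]
with $\delta_{w,i}$ essentially square-integrable, of degree $n_{w,i}$ say. If $w$ is archimedean, the $\delta_{w,i}$ become unitary after one common twist. They are of the following kinds:
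\begin{itemize}
\item[--] characters of $\C^\times$, if $w$ is complex;
\item[--] discrete series of $\GL_2(\R)$, together with one character of $\R^\times$ when $n$ is odd, if $w$ is real and splits $D$;
\item[--] irreducible representations of $\mathbf H^\times$, otherwise.
\end{itemize}

\begin{dfn}\label{dfn:sep}
A \emph{line} is a set $\{\rho\nu^k\mid k\in\mathbf Z\}$ with $\rho$ supercuspidal. A finite place $v$ is \emph{separated} if it splits $D$ and the supercuspidal supports of the $\delta_{v,i}$ lie on pairwise distinct lines.
\end{dfn}

At an unramified place, the ratio of two Satake parameters has absolute value less than $q_v$ \cite{JS}. Such a place is therefore separated as soon as the parameters are distinct. From now on $S$ is a finite set of separated places. We enlarge $E$ so that, for $v\in S$, it contains $q_v^{1/2}$ and each $\delta_{v,i}$ is defined over it.

For $w\in S\cup\Sigma_\infty$ put $\fa_w^*=\C^{r_w}$. For $\xi\in\fa_w^*$, the representation
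\[
 \delta_{w,1}\nu^{t\xi_1}\times\dots\times\delta_{w,r_w}\nu^{t\xi_{r_w}}
 \quad\text{over }\C[t]/(t^2),\qquad \nu^{t}=1+t\log\nu,
\]
is a self-extension of $\pi_w$. By the Yoneda product, $\xi$ acts with degree one on
\[
 \cE_w(\pi,V)=\begin{cases}H^\bullet(\fg_w,K_w;\pi_w\otimes V_w)&\text{if }w\in\Sigma_\infty,\\
 \Ext^\bullet_{G_w}(\pi_w,\pi_w)&\text{if }w\in S.\end{cases}
\]

\subsection{Local cohomology}

We shall use three standard facts.

(a) Let $w$ be archimedean, and let $Q$ be a parabolic subgroup with Levi subgroup $L$ and nilradical $\mathfrak u$. Let $X$ be a representation of $L$ of finite length with a single generalized infinitesimal character. By Kostant's theorem, at most one constituent $W\subset H^l(\mathfrak u,V_w)$ has the dual infinitesimal character. Then
\[
 H^\bullet(\fg_w,K_w;\Ind_QX\otimes V_w)\cong H^{\bullet-l}(\mathfrak l,K_w\cap L;X\otimes W),
\]
and the left side vanishes if there is no such $W$. The isomorphism is natural in $X$ and compatible with connecting maps \cite[III.3.3]{BW}.

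(b) Let $X_1,\dots,X_r$ be irreducible representations of $p$-adic general linear groups, supported on distinct lines. Let $Z_i$ have finite length, with all constituents having the supercuspidal support of $X_i$. Then induction gives an isomorphism
\[
 \bigotimes_i\Ext^\bullet(X_i,Z_i)\xrightarrow{\ \sim\ }\Ext^\bullet(X_1\times\dots\times X_r,\ Z_1\times\dots\times Z_r).
\]
Indeed, by the geometric lemma \cite{BZ}, the only constituent of the Jacquet module of $X_1\times\dots\times X_r$ with the relevant support is $\boxtimes_iX_i$, and it occurs once. Now apply Frobenius reciprocity and the K\"unneth formula.

(c) For representations with a central character, the cohomology groups above split naturally as $h^{\rm ss}\otimes\ext(\C\log\nu)$. Here $h^{\rm ss}$ is cohomology modulo the split centre if $w$ is archimedean, and is $\Ext$ with fixed central character if $w$ is finite. This follows from the Hochschild--Serre sequence for the centre, on which $\log\nu$ is non-zero.

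\begin{lem}\label{lem:free}
The space $\cE_w(\pi,V)$ is a free module of rank one over $\ext\fa_w^*$.
\end{lem}

\begin{proof}
By (a) and (b) we may suppose $r_w=1$. By (c) it remains to see that $h^{\rm ss}$ is one-dimensional. At an archimedean place this is the cohomology of a character, of a representation of $\mathbf H^\times$, or of a discrete series of $\GL_2(\R)$ relative to $\mathrm O(2)$, and the claim is classical. At a finite place, a square-integrable representation has no self-extensions of positive degree with fixed central character \cite{OS}.
\end{proof}

\subsection{The period map}

Let $H$ be one of $G,\tG,M,P$, and let $W$ be a representation of $H(F)$ over $E$. Put
\[
 Y^H_{\mathcal K}=H(F)\backslash H(\A)/K_\infty\mathcal K,\qquad
 C(H,W)=\varinjlim_{\mathcal K}C^\bullet(Y^H_{\mathcal K},W).
\]
Here $\mathcal K$ runs over neat compact open subgroups, and $C^\bullet$ denotes cochains on smooth singular simplices. Thus $C(H,W)$ is a complex of smooth representations of $H(\A_f)$ over $E$. We do not divide by $\R_{>0}$; doing so would not change the homotopy type.

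Suppose that $H$ is reductive and that $\varpi$ is an irreducible space of automorphic forms on $H(\A)$ whose finite part is defined over $E$. Put
\begin{align*}
 \cH_S(\varpi,W)&=\Hom_{H^S}\bigl(\varpi^S,\ \Ext^\bullet_{H_S}(\varpi_S,C(H,W))\bigr)&&\text{(over $E$)},\\
 \cE_S(\varpi,W)&=H^\bullet(\mathfrak h,K_\infty;\varpi_\infty\otimes W)\otimes\Ext^\bullet_{H_S}(\varpi_S,\varpi_S)&&\text{(over $\C$)}.
\end{align*}
By Shapiro's lemma, the $\Ext$ group in the first line is, at each level, a finite sum of groups $H^\bullet(\Gamma,\Hom_E(\varpi_S,W))$ with $\Gamma\subset H(F)$ an $S$-arithmetic subgroup. The complex $C^\bullet(\mathfrak h,K_\infty;\varpi\otimes W)$ consists of differential forms, and integration over simplices gives the \emph{period map}
\[
 \per\colon\cE_S(\varpi,W)\longrightarrow\cH_S(\varpi,W)\otimes_E\C .
\]
The space $\cH_S^\bullet$ of the introduction is $\cH_S(\pi,V)$. For $k\in\mathbf Z$, multiplication by the $\Q$-valued function $\nu_f^k$ gives an $E$-linear isomorphism
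\begin{equation}\label{eq:twist}
 \cH_S(\pi,V)\cong\cH_S(\pi\nu^k,V\otimes\nu_\infty^{-k})
\end{equation}
compatible with the period maps.

By Lemma~\ref{lem:free}, the space $\cE_S(\pi,V)=\bigotimes_w\cE_w(\pi,V)$ is free of rank one over the exterior algebra of $\bigoplus_w\fa_w^*$. Let $b$ be the degree of a generator, and put $\xi_0=(1,\dots,1)\in\bigoplus_w\fa_w^*$. Then
\[
 \fa_S^*=\Bigl(\bigoplus_w\fa_w^*\Bigr)\Big/\C\xi_0 .
\]
Let $z$ be the vector with $z_{w,i}=[F_w:\R]\,n_{w,i}$ for $w\in\Sigma_\infty$ and $z_{w,i}=0$ for $w\in S$. Its annihilator $\fb_S\subset\bigoplus_w\fa_w^*$ consists of the deformations which are trivial on $\R_{>0}$. It is a complement to $\C\xi_0$.

\begin{prop}\label{prop:per}
The period map for $\pi$ is surjective, with kernel $\xi_0\cE_S(\pi,V)$. Consequently $\cH_S(\pi,V)\otimes\C$ is free of rank one over $\ext\fa_S^*$.
\end{prop}

\begin{proof}
Let $\cA$ be the space of automorphic forms on which $\R_{>0}$ acts as it does on $\pi$. By Franke's theorem \cite[Theorem 18]{Fr}, the complex $C^\bullet(\fg,K_\infty\R_{>0};\cA\otimes V)$ is quasi-isomorphic to $C(G,V)\otimes\C$, equivariantly for $G(\A_f)$. The space $\cA$ is the direct sum of its components along cuspidal supports \cite{FS}.

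By the classification theorem of Jacquet and Shalika \cite{JS}, together with \cite{Ba,BR} if $D\ne F$, the Hecke eigenvalues of $\pi$ occur in only one component. By multiplicity one, that component is $\pi$. Hence $\per$ restricts to an isomorphism on $(\ext\fb_S)\,\cE_S^b(\pi,V)$, which is a complement to $\xi_0\cE_S(\pi,V)$.

The inclusion of $\pi$ in the smooth functions on $G(F)\backslash G(\A)$ factors through $\pi\oplus\pi\log\nu$. At the places of $S\cup\Sigma_\infty$, this is the self-extension with class $\xi_0$. The long exact sequence shows that $\per$ kills the image of $\xi_0$.
\end{proof}

\section{Speh representations}\label{sec:speh}

In this section and the next, $\mu$ is regular.

\subsection{Definition and coefficients}

Put $\pi_0=\pi\nu^{(1-n)/2}$. Define representations of $M(\A)$ by
\[
 \sigma=\pi\boxtimes\pi\nu^{1-n},\qquad \sigma^+=\pi\nu\boxtimes\pi\nu^{-n}.
\]
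The modulus character of $P$ is $\nu^n\boxtimes\nu^{-n}$, so
\[
 I^-:=\Ind_P\sigma=\pi_0\nu^{-1/2}\times\pi_0\nu^{1/2},\qquad
 I^+:=\Ind_P\sigma^+=\pi_0\nu^{1/2}\times\pi_0\nu^{-1/2}.
\]
At each place, $I_w^+$ is a standard module. Its Langlands quotient $J_w$ occurs in it once, and is the unique irreducible subrepresentation of $I_w^-$. In particular $J_f\subset I_f^-$ is defined over $E$.

By M{\oe}glin and Waldspurger \cite{MW}, and by \cite{Ba,BR} for inner forms, the discrete spectrum of $\tG$ with cuspidal support $\{\pi_0\nu^{1/2},\pi_0\nu^{-1/2}\}$ is a single copy of $J=\bigotimes_wJ_w$. It is spanned by residues at a simple pole of the Eisenstein series, and the constant term along $P$ embeds it in $I^-$.

At an embedding $\tau$, the infinitesimal character of $I_\infty^-$ consists of the numbers
\[
 \mu_{\tau,i}-i+\tfrac12,\qquad \mu_{\tau,i}-i+\tfrac32\qquad(1\le i\le n).
\]
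These are distinct because $\mu$ is regular. They therefore form the infinitesimal character of an algebraic representation $V_\lambda$ of $\tG$. Put $\tV=V(\lambda,\varepsilon)$. By Kostant's theorem,
\[
 V_M=V(\mu,\varepsilon)\boxtimes V(\mu+1-n,\varepsilon)=V\boxtimes(V'\otimes\nu_\infty^{n-1})
\]
occurs exactly once in $H^\bullet(\fn,\tV)$, say in degree $\ell$.

\subsection{One square-integrable factor}

Fix $w\in S\cup\Sigma_\infty$. Put $r=r_w$ and $\delta_i=\delta_{w,i}\nu^{(1-n)/2}$. For $\delta$ one of the $\delta_i$, put
\[
 B^\pm(\delta)=\delta\nu^{\pm1/2}\times\delta\nu^{\mp1/2}.
\]
These representations are reducible. Let $J(\delta)\subset B^-(\delta)$ be the Langlands quotient of $B^+(\delta)$.

Suppose first that $w$ is finite, and put $h(X)=\Ext^\bullet(J(\delta),X)$. Write $\delta\nu^{-1/2}$ and $\delta\nu^{1/2}$ as the segments $[0,k-1]$ and $[1,k]$ of a line. Consider the Jacquet module of $B^-(\delta)$ along the inducing parabolic subgroup. By the geometric lemma, it contains $\delta\nu^{-1/2}\boxtimes\delta\nu^{1/2}$ once, and
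\begin{equation}\label{eq:support}
 \text{every other constituent has $k$ in the support of its first factor.}
\end{equation}
By Frobenius reciprocity, the distinguished constituent belongs to the Jacquet module of $J(\delta)$.

If $w$ is archimedean, let $h(X)$ be the $(\fg,K)$-cohomology of $X$ with coefficients in an irreducible finite-dimensional representation such that $h(B^-(\delta))\ne0$.

In both cases Lemma~\ref{lem:free}, with (a) or \eqref{eq:support}, shows that $h(B^-(\delta))$ is free over $\ext(\C\xi'\oplus\C\xi'')$ on one generator $x$. Here $\xi'$ and $\xi''$ deform the two factors by $\nu^t$.

\begin{lem}\label{lem:block}
The image of $h(J(\delta))\to h(B^-(\delta))$ is spanned by $x$ and $(\xi'+\xi'')x$.
\end{lem}

\begin{proof}
We drop $\delta$ from the notation. By (c) it suffices to treat $h^{\rm ss}$. The space $h^{\rm ss}(B^-)$ has basis $x$ and $(\xi'-\xi'')x$. We must show that the first vector lies in the image and that the second does not.

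Let $w$ be archimedean. Since $\mu$ is regular, $B^-/J$ is irreducible and essentially tempered \cite{Ta,BR}. The cohomology is as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
group & $\deg x$ & $h^{\rm ss}(J)$ vanishes outside & $h^{\rm ss}(B^-/J)$ vanishes below\\ \hline
$\GL_2(\R)$ & $0$ & $0,\ 2$ & $1$\\
$\GL_2(\C)$ & $0$ & $0,\ 3$ & $1$\\
$\GL_4(\R)$ & $3$ & $3,\ 6$ & $4$\\
$\GL_2(\mathbf H)$ & $1$ & $1,\ 4$ & $2$
\end{tabular}
\end{center}
In the first two rows $J$ is a character. In the last two, the Kostant degree in (a) is $1$, and each discrete series of $\GL_2(\R)$ adds $1$ to $\deg x$. In these rows $J$ is cohomologically induced from a character of $\GL_2(\C)$, so its cohomology is a shift of that of $\mathrm{SU}(2)$; see \cite{Sp,VZ}, and \cite[VI.4]{BW} for $\mathrm{SL}_2(\mathbf H)=\mathrm{Spin}(5,1)$. The last column is the lower end of the tempered range \cite[III.5]{BW}.

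By the last column and the long exact sequence, $x$ lies in the image. By the third column, the image is zero in degree $\deg x+1$.

Now let $w$ be finite. Then $x$ is the inclusion $J\subset B^-$, which is the image of the identity. Let $B_t^-$ be the deformation of $B^-$ over $\C[t]/(t^2)$ in the direction $\xi'-\xi''$. Let $B_t^+$ be the product of the same two factors in the opposite order. If $(\xi'-\xi'')x$ came from $\Ext^1(J,J)$, there would be a subrepresentation $J_t\subset B_t^-$ with reduction $J$ modulo $t$ and with $J_t\cap tB_t^-=tJ$.

Let $R(s)$ be the normalized intertwining operator from $\delta\nu^{s/2}\times\delta\nu^{-s/2}$ to $\delta\nu^{-s/2}\times\delta\nu^{s/2}$. It satisfies $R(-s)R(s)=1$, is holomorphic at $s=1$, and has at most a simple pole at $s=-1$ \cite[I.6]{MW}. Evaluating $(s+1)R(s)$ and $R(-s)$ at $s=-1+2t$ gives maps
\[
 R^-\colon B_t^-\to B_t^+,\qquad R^+\colon B_t^+\to B_t^-,\qquad R^+R^-=2t .
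\]
We have $\Hom(J,B^+)=0$, since $B^+$ is reducible and has $J$ as its unique irreducible quotient, with multiplicity one. Hence $R^-$ kills $J$ modulo $t$. It follows that $R^-$ kills $tJ$ and maps $J_t$ into $tB_t^+\cong B^+$. The induced map $J\to B^+$ is again zero, so $R^-J_t=0$. Then $tJ=tJ_t=0$, a contradiction.
\end{proof}

\subsection{The local restriction map}

For a representation $X$ of $\tG_w$, put
\[
 h_w(X)=\begin{cases}H^\bullet(\widetilde\fg_w,K_w;X\otimes\tV_w)&\text{if }w\in\Sigma_\infty,\\
 \Ext^\bullet_{\tG_w}(J_w,X)&\text{if }w\in S.\end{cases}
\]
If $w\in S$, apply \eqref{eq:support} on each line. This shows that $\sigma_w$ is the only constituent of $(I_w^-)_N$ with its supercuspidal support, and that it occurs once. Hence $\sigma_w$ is a canonical direct summand of $(J_w)_N$, defined over $E$. Using this fact or (a), we get an isomorphism
\[
 h_w(I_w^-)\cong\cE_w(\pi,V)\otimes\cE_w(\pi,V'),
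\]
up to a shift of degree. It respects the action of $\fa_w^*\oplus\fa_w^*$. Let $x_w$ be a generator of this module. Let
\[
 \rho_w\colon h_w(J_w)\longrightarrow\cE_w(\pi,V)\otimes\cE_w(\pi,V')
\]
be the map induced by $J_w\subset I_w^-$. For a vector space $A$, let $\Delta\colon\ext A\to\ext A\otimes\ext A$ be the algebra homomorphism with $\Delta(\xi)=\xi\otimes1+1\otimes\xi$ for $\xi\in A$.

\begin{prop}\label{prop:local}
The image of $\rho_w$ is $\Delta(\ext\fa_w^*)\,x_w$.
\end{prop}

\begin{proof}
For $i\ne j$, the product $\delta_i\nu^{1/2}\times\delta_j\nu^{-1/2}$ is irreducible. To see this we distinguish three cases.
\begin{itemize}
\item[--] If $w\in S$, the two factors lie on different lines.
\item[--] If $w$ is complex, their ratio is $z^{k+1}\bar z^{-k+1}$, with $|k|\ge2$ by regularity. The two exponents have opposite signs.
\item[--] If $w$ is real, attach to each factor the interval spanned by its infinitesimal character. The intervals of $\delta_i$ and $\delta_j$ are concentric, and by regularity their radii differ by at least $2$. After the twists, one interval still lies in the interior of the other.
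\end{itemize}
These are the usual irreducibility criteria; see \cite{BZ}, and \cite{Ta,BR} for the archimedean cases.

The intertwining operator which exchanges two such factors depends meromorphically on one variable, the difference of the twists. Its leading coefficient at our point is a non-zero map between irreducible representations. After multiplication by a scalar function, the operator is therefore holomorphic and invertible there. Composing such exchanges gives isomorphisms
\[
 I_w^\pm\cong B^\pm(\delta_1)\times\dots\times B^\pm(\delta_r)
\]
which extend to first-order deformations of all $2r$ factors. The product $J(\delta_1)\times\dots\times J(\delta_r)$ is the image of a non-zero map $I_w^+\to I_w^-$, so it is $J_w$.

By (a) and the K\"unneth formula, or by (b), the map $\rho_w$ is now the tensor product of the maps $h(J(\delta_i))\to h(B^-(\delta_i))$. This identification respects the deformation classes $\xi_i'$ and $\xi_i''$. By Lemma~\ref{lem:block}, the image is generated from $x_w$ by the classes $\xi_i'+\xi_i''$.
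\end{proof}

\section{Restriction to the boundary}\label{sec:bdry}

\subsection{Residual classes}\label{sec:res}

\begin{lem}\label{lem:res}
The period map $\cE_S(J,\tV)\to\cH_S(J,\tV)\otimes\C$ is surjective.
\end{lem}

\begin{proof}
Consider automorphic forms on $\tG(\A)$ on which $\R_{>0}$ acts as it does on $J$. For a subquotient $X$ of this space, put
\[
 \mathsf H(X)=\Ext^\bullet_{\tG_S}\bigl(J_S,\ C^\bullet(\widetilde\fg,K_\infty\R_{>0};X\otimes\tV)\bigr).
\]
Let $\cA_J$ be the component with the cuspidal support of $J$. As in Proposition~\ref{prop:per}, no other component has the Hecke eigenvalues of $J$. Thus
\[
 \cH_S(J,\tV)\otimes\C=\Hom_{\tG^S}(J^S,\mathsf H(\cA_J)).
\]

Let $y(g_1,g_2)=\log\nu(g_1)-\log\nu(g_2)$ on $M(\A)$. The constant term along $P$ embeds $\cA_J$ in $Q\oplus\Ind_P(\sigma\otimes\C[y])$, where $Q=\Ind_P(\sigma^+\otimes\C[y])$. We claim that the first projection gives an exact sequence
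\[
 0\longrightarrow J\longrightarrow\cA_J\longrightarrow Q\longrightarrow0 .
\]
This is the Franke filtration in our situation. A form in the kernel has only negative cuspidal exponents. It is therefore square-integrable up to twist \cite[I.4.11]{MW2}, and so lies in $J$. For surjectivity, let $f_s$ be a holomorphic section passing through $I^+$. Its Eisenstein series has constant term $f_s+M(s)f_s$, where $M(s)$ is the global intertwining operator. The Laurent coefficients of the series lie in $\cA_J$ and project to the Taylor coefficients of $f_s$, and these span $Q$.

Next we show that $\Hom_{\tG^S}(J^S,\mathsf H(Q))=0$. Choose a finite place $v\notin S$ at which $D$ splits and $\pi$ is unramified, and write $\pi_{0,v}=\chi_1\times\dots\times\chi_n$. Since induction is exact, $\mathsf H(Q)=\Ind_{P_v}Z$ as a representation of $\tG_v$, where all irreducible subquotients of $Z$ are isomorphic to $\sigma_v^+$. By Frobenius reciprocity, it is enough to show that $\sigma_v^+$ does not occur in $(J_v)_N$.

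The spherical representation $J_v$ is a subquotient of the product of the $n$ characters $\chi_i\circ\det$ of $\GL_2$. By the geometric lemma, each constituent of its normalized Jacquet module has some $\chi_i\nu^{-1/2}$ in the support of the first factor. For $\sigma_v^+$ that support is $\{\chi_j\nu^{1/2}\}_j$. An equality $\chi_i=\chi_j\nu$ is impossible because $\chi_1\times\dots\times\chi_n$ is irreducible. This proves the vanishing.

Consequently every map $J^S\to\mathsf H(\cA_J)$ takes values in the image of $\mathsf H(J)$. The representation $\mathsf H(J)$ is a direct sum of copies of $J^S$, so the map lifts to it. The lemma follows.
\end{proof}

\subsection{Rationality of the restriction}

\begin{lem}\label{lem:bdry}
In the derived category of smooth representations of $P(\A_f)$ over $E$, there is a morphism
\[
 \rho\colon C(\tG,\tV)\longrightarrow C(M,V_M)[-\ell]
\]
with the following description on differential forms: restrict to $P(\A)$, take the constant term along $N$, and project $\ext\fn^*\otimes\tV$ onto $V_M[-\ell]$.
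\end{lem}

\begin{proof}
This is the usual description of a boundary stratum \cite[Chapter 4]{HR}. We recall why it holds for complexes over $E$. Let $\Omega$ be the complex of polynomial differential forms on $\mathrm{Res}_{F/\Q}(P/M)$ with values in $\tV$. It is a resolution of $\tV$ by representations of $P(F)$ over $E$. Its subcomplex of $N$-invariants is $\ext\fn^*\otimes\tV$, on which $P$ acts through $M$. We obtain equivariant maps
\[
 C(\tG,\tV)\longrightarrow C(P,\tV)\xrightarrow{\ \sim\ }C(P,\Omega)\longleftarrow C(M,\ext\fn^*\otimes\tV).
\]
The last map is a quasi-isomorphism, by van Est's theorem applied to the fibres of $Y^P\to Y^M$. Since $M$ is reductive, $V_M[-\ell]$ is a direct summand of the complex $\ext\fn^*\otimes\tV$ over $E$. This defines $\rho$.

Over $\C$, pull back polynomial forms along $P(F_\infty)/K_\infty\to P(F_\infty)/M(F_\infty)$. This inverts the middle arrow on de Rham complexes, and turns the last arrow into the inclusion of the $N(\A)$-invariant forms. The constant term is a left inverse of that inclusion, which gives the stated description.
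\end{proof}

Choose non-zero elements $x\in\cH_S^b(\pi,V)$ and $x'\in\cH_S^b(\pi,V')$.

\begin{prop}\label{prop:rat}
The subspace $\Delta(\ext\fa_S^*)(x\otimes x')$ of $\cH_S(\pi,V)\otimes_E\cH_S(\pi,V')\otimes_E\C$ is defined over $E$.
\end{prop}

\begin{proof}
The functor of $N_S$-coinvariants is exact and is left adjoint to inflation. Also $\sigma_S$ is a direct summand of $(J_S)_N$ over $E$. Hence $\rho$ induces $E$-linear, $P^S$-equivariant maps
\begin{align*}
 \Ext^\bullet_{\tG_S}(J_S,C(\tG,\tV))&\longrightarrow\Ext^{\bullet-\ell}_{M_S}((J_S)_N,C(M,V_M))\\
 &\longrightarrow\Ext^{\bullet-\ell}_{M_S}(\sigma_S,C(M,V_M)).
\end{align*}
An element $c\in\cH_S(J,\tV)$ thus gives a map $\rho(c)$ from $J^S$ to the last group.

By Lemma~\ref{lem:res}, we can write $c=\per(e)$ with $e\in\cE_S(J,\tV)=\bigotimes_wh_w(J_w)$. The constant term on $J$, restricted to $P(\A)$, is the composite $J\subset I^-\to\sigma$. This composite is a tensor product of local maps. By Lemma~\ref{lem:bdry}, the map $\rho(c)$ therefore factors through $J^S\to\sigma^S$, and up to a non-zero constant independent of $c$ we have
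\[
 \rho(c)=\per\bigl((\textstyle\bigotimes_w\rho_w)(e)\bigr).
\]
So $\rho$ defines an $E$-linear map
\[
 \cH_S(J,\tV)\longrightarrow\cH_S(\sigma,V_M)\cong\cH_S(\pi,V)\otimes_E\cH_S(\pi,V'),
\]
where the isomorphism comes from the K\"unneth formula and \eqref{eq:twist}. By Propositions~\ref{prop:local} and \ref{prop:per}, the complexified image of this map is the subspace in the statement.
\end{proof}

\section{$S$-units and periods}\label{sec:main}

\subsection{The $S$-unit theorem}

\begin{lem}\label{lem:hopf}
Let $A$ be a finite-dimensional complex vector space. Let $\mathcal R$ and $\mathcal R'$ be graded $E$-structures on the vector space $\ext A$, both containing $1$. If $\Delta(\ext A)$ is defined over $E$ with respect to $\mathcal R\otimes\mathcal R'$, then $\mathcal R=\mathcal R'=\ext_E\mathcal R^1$.
\end{lem}

\begin{proof}
The projection of $\Delta(\ext A)$ to $\ext A\otimes1$ is bijective and defined over $E$. Its inverse is $\Delta$, so $\Delta(\mathcal R)\subset\mathcal R\otimes\mathcal R'$. Projecting to $1\otimes\ext A$ gives $\mathcal R\subset\mathcal R'$, hence $\mathcal R=\mathcal R'$.

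Iterate $\Delta$ and take the component of degree $(1,\dots,1)$. This gives the antisymmetrization map $\ext^iA\to A^{\otimes i}$, which therefore carries $\mathcal R^i$ into $(\mathcal R^1)^{\otimes i}$. Its composite with the wedge product is multiplication by $i!$. Hence $\mathcal R^i\subset\ext^i_E\mathcal R^1$, and the two spaces have the same dimension.
\end{proof}

\begin{thm}\label{thm:main}
Suppose that $\mu$ is regular, or that $l_0\le1$. There is a unique $E$-structure $U_S=U_S(\pi,\varepsilon)$ of $\fa_S$ such that
\begin{equation}\label{eq:main}
 \cH_S^{b+i}(\pi,V)=\bigl(\ext^i_E\,U_S^\vee\bigr)\cdot\cH_S^b(\pi,V)\qquad(i\ge0).
\end{equation}
The map $\ord(u)=(-u_{v,i}/\log q_v)_{v\in S,\,i}$ carries $U_S$ onto $\bigoplus_{v\in S}E^{r_v}$, with kernel $U_\emptyset$.
\end{thm}

\begin{proof}
Let $x$ span $\cH_S^b(\pi,V)$. The case $i=1$ of \eqref{eq:main} forces the definition
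\[
 U_S^\vee=\{\xi\in\fa_S^*\mid \xi x\in\cH_S^{b+1}(\pi,V)\}.
\]
By Proposition~\ref{prop:per} this is an $E$-structure of $\fa_S^*$. Let $U_S$ be the dual structure.

Suppose that $\mu$ is regular. Use $x$ and $x'$ to identify the complexifications of $\cH_S(\pi,V)$ and $\cH_S(\pi,V')$ with $\ext\fa_S^*$. Then Proposition~\ref{prop:rat} and Lemma~\ref{lem:hopf} give \eqref{eq:main}. The Koszul signs which arise depend only on degrees, so they do not affect rationality.

For arbitrary $\mu$, let $\xi_{v,i}$ be the standard basis of $\fa_v^*$, for $v\in S$. Let $\mathfrak t$ be the $E$-span of the vectors $\xi_{v,i}/\log q_v$. The function $\log\nu/\log q_v$ takes integer values on $G_v$ and its Levi subgroups. The self-extensions of $\pi_S$ given by $\mathfrak t$ are therefore defined over $E$, and they act on $\cH_S(\pi,V)$ through the first argument of $\Ext$. By (b), (c) and Lemma~\ref{lem:free}, the Yoneda algebra of $\pi_S$ is an exterior algebra. So this action agrees with the action of $\mathfrak t\subset\fa_S^*$, up to a sign depending on the degree. Thus $\mathfrak t$ preserves $\cH_S(\pi,V)$, and $\mathfrak t\subset U_S^\vee$.

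The codimension of $\mathfrak t$ in $U_S^\vee$ is $l_0$. If $l_0\le1$, then $(\ext_E U_S^\vee)x$ is generated over $\ext_E\mathfrak t$ by $x$ and $U_S^\vee x$. It is therefore contained in $\cH_S(\pi,V)$, and \eqref{eq:main} follows by counting dimensions.

Finally, the edge map $\Ext^q_{G_S}(\pi_S,C)\to\Hom_{G_S}(\pi_S,H^q(C))$, for $C=C(G,V)$, gives an $E$-linear map $\cH_S(\pi,V)\to\cH_\emptyset(\pi,V)$. Over $\C$ it is induced by the projection $\fa_S^*\to\fa_\emptyset^*$, whose kernel is $\mathfrak t\otimes\C$. Hence
\[
 0\longrightarrow\mathfrak t\longrightarrow U_S^\vee\longrightarrow U_\emptyset^\vee\longrightarrow0
\]
is exact. The dual sequence is the last assertion.
\end{proof}

\subsection{Whittaker periods}

Let $(\xi_j)$ be the basis of $\fa_S^*$ obtained by omitting one fixed archimedean coordinate vector. Let $(u_k)$ be an $E$-basis of $U_S$. We call $\mathrm{Reg}_S=(\langle\xi_j,u_k\rangle)_{j,k}$ the \emph{regulator matrix}.

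Suppose now that $G=\GL_n$. Give $\pi_f$ the $E$-structure coming from its Whittaker model, and fix a bottom-degree class in the cohomology of the archimedean Whittaker model. These choices determine a generator $e\in\cE_S^b(\pi,V)$. By the definition of the Whittaker period \cite{RS}, the class $x=p(\pi,\varepsilon)^{-1}\per(e)$ is $E$-rational.

\begin{cor}\label{cor:whit}
Assume the hypothesis of Theorem~$\ref{thm:main}$. There is an $E$-basis of $\cH_S^{b+i}(\pi,V)$ in which the classes $\per(\xi_{j_1}\cdots\xi_{j_i}e)$, for $j_1<\dots<j_i$, have the matrix
\[
 p(\pi,\varepsilon)\cdot\ext^i\mathrm{Reg}_S .
\]
Moreover $\det\mathrm{Reg}_S\in E^\times\cdot\det\mathrm{Reg}_\emptyset\cdot\prod_{v\in S}(\log q_v)^{r_v}$.
\end{cor}

\begin{proof}
Take the basis $u_{k_1}^\vee\cdots u_{k_i}^\vee x$ given by \eqref{eq:main}, and expand $\xi_j=\sum_k\langle\xi_j,u_k\rangle u_k^\vee$. For the determinant, extend a basis of $U_\emptyset$ to a basis of $U_S$. The regulator matrix is then block triangular, and the last assertion of Theorem~\ref{thm:main} describes the new block.
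\end{proof}

\begin{rem}
The exponent $r_v$ is the order of the pole of $L(s,\pi_v\times\pi_v^\vee)$ at $s=0$. Enlarging $S$ therefore changes $\det\mathrm{Reg}_S$ by the same logarithms as it changes the leading coefficient at $s=0$ of the partial $L$-function of $\pi\times\pi^\vee$. This is the behaviour seen in the $S$-class number formula.
\end{rem}

\subsection{Abel--Jacobi invariants of Hecke operators}\label{sec:AJ}

Let $G$ again be any inner form. Take $S=\{v\}$, where $v$ splits $D$ and $\pi_v$ is unramified with distinct Satake parameters $\alpha_1,\dots,\alpha_n$. Let $\mathcal K=\mathcal K_v\mathcal K^v$ be neat, with $\mathcal K_v$ maximal compact. The Hecke operators away from $v$ cut out an $E$-rational direct summand
\[
 H^q_\pi=\cH_\emptyset^q(\pi,V)\otimes_E\pi_f^{\mathcal K}\subset H^q(Y^G_{\mathcal K},V).
\]
Let $T$ be an element of the spherical Hecke algebra at $v$, with coefficients in $E$, whose Satake transform $\widehat T$ vanishes at $(\alpha_1,\dots,\alpha_n)$.

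Given $c\in H_\pi^q$, choose an $E$-valued cocycle $\gamma$ and a closed form $\omega\in C^q(\fg,K_\infty\R_{>0};\pi^{\mathcal K}\otimes V)$, both representing $c$. Write $\gamma-\omega=d\eta$, and $T\gamma=d\beta$ with $\beta$ an $E$-valued cochain. Since $T\omega=0$, the cochain $\beta-T\eta$ is closed. Define
\[
 \AJ_T(c)\in(H_\pi^{q-1}\otimes\C)/H_\pi^{q-1}
\]
to be the $\pi$-component of its class. It does not depend on the choices, because $T$ kills both $\pi^{\mathcal K}$ and $H_\pi^{q-1}$.

For $u\in\fa_{\{v\}}$, let $\bar u\in\fa_\emptyset$ be the vector obtained by discarding the coordinates at $v$ and subtracting the multiple of $z$ which makes the sum of the coordinates zero. We call $\bar u$ the \emph{archimedean part} of $u$. Contraction with $\bar u$ is an operator $\iota_{\bar u}$ of degree $-1$ on $\ext\fa_\emptyset^*$, hence on $H_\pi^\bullet\otimes\C$.

\begin{thm}\label{thm:AJ}
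Suppose that $\mu$ is regular, or that $l_0\le1$. Choose $u\in U_{\{v\}}$ with $\ord(u)=(\alpha_i\,\partial\widehat T/\partial\alpha_i)_i$. Then, for all $q$ and all $c\in H_\pi^q$,
\[
 \AJ_T(c)\equiv\pm\,\iota_{\bar u}(c)\pmod{H_\pi^{q-1}},
\]
with a sign depending only on $q$.
\end{thm}

\begin{proof}
The element $u$ exists by Theorem~\ref{thm:main}. A twist by $\nu^t$ multiplies a Satake parameter by $q_v^{-t}$. Hence the derivative of $\widehat T$ in the direction $\xi\in\fa_v^*$ is $\langle\xi,u\rangle$.

Let $\mathcal C$ be the complex with
\[
 \mathcal C^q=C^q(Y^G_{\mathcal K},V)\oplus C^{q-1}(Y^G_{\mathcal K},V),\qquad d(\gamma,\beta)=(d\gamma,\,T\gamma-d\beta).
\]
The operator $T$ vanishes on $C^\bullet(\fg,K_\infty\R_{>0};\pi^{\mathcal K}\otimes V)$. This gives a splitting
\[
 H^q(\mathcal C)_\pi\otimes\C=(H_\pi^q\otimes\C)\oplus(H_\pi^{q-1}\otimes\C).
\]
In the notation above, $(\gamma,\beta)-d(\eta,0)=(\omega,\beta-T\eta)$. Thus $\AJ_T(c)$ is the second coordinate of any $E$-rational class whose first coordinate is $c$.

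Let $\mathcal P$ be the complex $\text{c-Ind}_{\mathcal K_v}^{G_v}E\xrightarrow{\,T\,}\text{c-Ind}_{\mathcal K_v}^{G_v}E$, placed in degrees $-1$ and $0$. Its terms are projective, and an $E$-rational spherical vector defines a morphism $\mathcal P\to\pi_v$. Mapping both into $C(G,V)^{\mathcal K^v}$, we obtain an $E$-linear map
\[
 \theta\colon\cH_{\{v\}}(\pi,V)\otimes_E\pi_f^{\mathcal K}\longrightarrow H^\bullet(\mathcal C)_\pi .
\]
Over $\C$, it is induced by the local map $\Ext^\bullet(\pi_v,\pi_v)\to H^\bullet(\Hom(\mathcal P,\pi_v))=\C\oplus\C[-1]$. The local map is the identity in degree $0$ and is zero in degrees $\ge2$. In degree $1$ it is computed by lifting the spherical vector to a self-extension and applying $T$. So it sends $\xi\in\fa_v^*$ to $\pm\langle\xi,u\rangle$.

Identify $\fa_{\{v\}}^*$ with $\fb_{\{v\}}=\fb_\emptyset\oplus\fa_v^*$, and $\fa_\emptyset^*$ with $\fb_\emptyset$. Let $x$ span $\cH_{\{v\}}^b(\pi,V)\cong\cH_\emptyset^b(\pi,V)$. By Theorem~\ref{thm:main} and linearity, we may suppose that
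\[
 c=a_1\cdots a_ix\otimes\varphi,\qquad a_j\in U_\emptyset^\vee,\quad \varphi\in\pi_f^{\mathcal K}\ \text{rational over }E.
\]
Lift each $a_j$ to an element $a_j+\zeta_j\in U_{\{v\}}^\vee$, with $\zeta_j\in\fa_v^*$. By \eqref{eq:main}, the class $(a_1+\zeta_1)\cdots(a_i+\zeta_i)x\otimes\varphi$ is $E$-rational. Its image under $\theta$ has first coordinate $c$. Hence
\[
 \AJ_T(c)\equiv\pm\sum_{j=1}^i(-1)^{j-1}\langle\zeta_j,u\rangle\,a_1\cdots\widehat{a_j}\cdots a_ix\otimes\varphi .
\]
Since $a_j$ annihilates $z$, we have $\langle a_j,\bar u\rangle+\langle\zeta_j,u\rangle=\langle a_j+\zeta_j,u\rangle\in E$. Each class $a_1\cdots\widehat{a_j}\cdots a_ix\otimes\varphi$ is $E$-rational, so we may replace $\langle\zeta_j,u\rangle$ by $-\langle a_j,\bar u\rangle$. The sum then becomes $-\iota_{\bar u}(c)$.
\end{proof}

\end{document}
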